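\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{General elements in anticanonical systems of\\
$n$-folds with contractions of nef value greater than $n-3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Text}{}[section]
\newtheorem{Example}[Text]{Example}
\newtheorem{Remark}[Text]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Text]{Theorem}
\newtheorem{Proposition}[Text]{Proposition}
\newtheorem{Lemma}[Text]{Lemma}
\numberwithin{equation}{Text}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
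\newcommand{\rd}[1]{\lfloor #1\rfloor}

\begin{document}
\maketitle

\begin{abstract}
We consider contractions of a terminal $n$-fold $Y$ to a base of positive
dimension such that $-(K_Y+(n-3)A)$ is relatively ample for some relatively
ample Cartier divisor $A$. We prove that, around every fibre of positive
dimension, a general anticanonical divisor has canonical singularities.
It suffices that $Y$ be log terminal, and terminal in codimension three.
For every $n\ge4$ the coefficient $n-3$ cannot be lowered, even for
flipping contractions.
\end{abstract}

\section{Introduction}
The purpose of this paper is to extend Kawakita's general elephant theorem
\cite{Ka03} to every dimension, under an optimal positivity condition.

Reid \cite{Re87} proposed that a general anticanonical divisor, or general
elephant, on a terminal threefold with a $K$-negative contraction should have
only Du Val singularities. Kawakita proved this when a prime divisor contracts
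to a compound Du Val point \cite{Ka03}, and later to any terminal point
\cite{Ka05}. When the central fibre is an irreducible curve it is due to Mori,
Koll\'ar and Prokhorov \cite{Mo88}, \cite{KM92}, \cite{MP09}.
Reducible curves are treated in \cite{MP21} under a restriction on the indices.
The survey \cite{Pr22} describes these results and the partial results for
del Pezzo fibrations.

From dimension four on, even a germ of a terminal quotient singularity may have
no elephant with canonical singularities. The ampleness of $-K_Y$ is therefore
not enough. We measure positivity against an ample Cartier divisor, as in
adjunction theory.

\begin{Theorem}\label{thm:main}
Let $f\colon Y\to(X\ni P)$ be a germ of a contraction from a variety of
dimension $n\ge3$, such that both $X$ and $f^{-1}(P)$ have positive dimension.
Assume that $Y$ is klt, and terminal outside a closed subset of codimension at
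least four. Assume that $-(K_Y+(n-3)A)$ is $f$-ample for an $f$-ample Cartier
divisor $A$. Then a general element in $|-K_Y|$ is normal and has at worst
canonical singularities. The same is true of $|-K_Y-jA|$ for $0\le j\le n-3$,
and $Y$ itself is canonical.
\end{Theorem}

Nothing is assumed about $\bQ$-factoriality, the relative Picard number, the
components of the fibre or the singularity $P$, and $f$ need not be birational.
For $n=3$ the hypothesis says that $Y$ is terminal and $-K_Y$ is $f$-ample,
so the main theorem of \cite{Ka03} is a special case. For $n\ge4$ the range
is the best possible.

\begin{Theorem}\label{thm:sharp}
For every $n\ge4$ and $\varepsilon>0$ there are a flipping contraction
$f\colon Y\to(X\ni P)$ from a terminal $n$-fold and an $f$-ample Cartier
divisor $A$ such that $-(K_Y+(n-3-\varepsilon)A)$ is $f$-ample and no element
in $|-K_Y|$ has canonical singularities.
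\end{Theorem}

The closest work in higher dimension is that of Andreatta and Tasin
\cite{AT16}. For terminal $Y$ in our range they showed that a general element
in $|A|$ is terminal, and Andreatta \cite{An18} used this to describe certain
divisorial contractions as weighted blowups. We cut $Y$ down to a terminal
threefold by the same method, which goes back to Ambro \cite{Am99} and
Kawamata \cite{Km00}. Two difficulties remain.

The first is that the threefold obtained carries an arbitrary $K$-negative
contraction, which the theorems quoted above do not cover. As in \cite{Ka03},
our tool is the singular Riemann--Roch formula. We apply it to
$\chi(D)-\chi(D+K)$, which would be the Euler characteristic of $D$ on an
elephant. We show, using a construction of Chen and Hacon \cite{CH11}, that this
number does not increase under a flip. This lets us imitate the analysis of
fixed components on K3 surfaces \cite{SD74} before a good elephant is known to
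exist. A bad elephant would produce a fixed component on another model, by an
extraction in the manner of Alexeev \cite{Al94} and Corti \cite{Co95}.

The second is that inversion of adjunction controls a lifted divisor only near
the threefold. In the passage from dimension three to four the connectedness
lemma just fails to apply, and we exclude the remaining centres with a
multiplier sheaf.

Section \ref{sec:prelim} fixes notation and collects the results we quote.
Section \ref{sec:num} contains the numerical lemmas, and Section \ref{sec:flip}
their behaviour under flops and flips. We treat threefolds in Section
\ref{sec:three} and prove (\ref{thm:main}) in Section \ref{sec:high}.
The examples in Section \ref{sec:ex} prove (\ref{thm:sharp}).

\section{Preliminaries and statements}\label{sec:prelim}
\begin{Text}
Varieties are quasi-projective over $\bC$. A \emph{contraction} is a projective
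morphism $f\colon Y\to X$ of normal varieties with $f_*\cO_Y=\cO_X$. For a germ
$P\in X$ we take $X$ affine and shrink it freely. The analytic germs of
\cite{Ka03} are algebraic by Artin's theorems, as explained there.
On a threefold we write $L=-K$. We keep the same letter for a divisor and its
transform under a small birational map.

Let $X$ be affine and $D$ a $\bQ$-Cartier Weil divisor on $Y$. By $|D|$ we mean
a finite dimensional system whose sections generate $f_*\cO_Y(D)$.
For a prime divisor $G$ over $Y$, possibly on $Y$, we write $a(G,Y)$ for its
discrepancy and $\ord_G\cM$ for the least order along $G$ of a member of a
system $\cM$. A pair $(Y,\sum c_i\cM_i)$ is \emph{klt} if
$\sum c_i\ord_G\cM_i<a(G,Y)+1$ for every $G$. It is \emph{canonical}, respectively
\emph{terminal}, if this sum is at most, respectively less than, $a(G,Y)$ for
every exceptional $G$. The usual theorems apply to these pairs on replacing
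each system by the average of many general members.
\end{Text}

We shall prove the following two statements.

\begin{Theorem}\label{thm:three}
Let $f\colon Y\to X$ be a contraction from a terminal threefold to an affine
variety of positive dimension, with $L$ $f$-ample. Then
$\ord_G|L|\le a(G,Y)$ for every prime divisor $G$ over $Y$.
\end{Theorem}

\begin{Theorem}\label{thm:high}
In the situation of \textup{(\ref{thm:main})} put $N=-(K_Y+(n-3)A)$.
Then the pair $(Y,|N|+(n-3)|A|)$ is klt around $f^{-1}(P)$.
\end{Theorem}

\begin{Text}
(\ref{thm:high}) implies (\ref{thm:main}). Indeed $(Y,|-K_Y-jA|)$ is then klt
for $0\le j\le n-3$. By Bertini's theorem on a log resolution, $(Y,S)$ is plt
for a general member $S$. As $K_Y+S$ is Cartier, its discrepancies are
integers, so $(Y,S)$ and $Y$ are canonical. By adjunction $S$ is normal, klt
and Gorenstein, hence canonical.
\end{Text}

\begin{Text}
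We use three standard theorems. Here $f\colon Y\to X$ is a contraction and
$\Delta\ge0$.
\begin{enumerate}
\item (Vanishing \cite[1-2-5, 1-2-6]{KMM87}.) If $(Y,\Delta)$ is klt, $D$ is a
$\bQ$-Cartier Weil divisor and $D-K_Y-\Delta$ is $f$-nef and $f$-big, then
$R^if_*\cO_Y(D)=0$ for $i>0$.
\item (Inversion of adjunction \cite[5.50]{KM98}.) For a normal Cartier divisor
$H$, the pair $(Y,H+\Delta)$ is plt near $H$ if and only if $(H,\Delta|_H)$ is
klt. It suffices that $H$ be Cartier in codimension two.
\item (Connectedness \cite[17.4]{Ko92}.) If $-(K_Y+\Delta)$ is $f$-ample, then
the non-klt locus of $(Y,\Delta)$ meets each fibre in a connected set.
\end{enumerate}
We also recall that on a klt variety $\cO_Y(D)$ is Cohen--Macaulay for every
$\bQ$-Cartier Weil divisor $D$ \cite[5.25]{KM98}.
\end{Text}

\begin{Text}\label{txt:mmp}
Let $V\to X$ be a contraction from a $\bQ$-factorial terminal threefold with
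$L$ nef and big over $X$. By \cite{BCHM}, for any $\bQ$-divisor $D$ we can run
the $D$-minimal model program over $X$ with scaling of $L$, and it terminates.
We let $t$ increase from $0$ to $1$ and keep $(1-t)L+tD$ nef. Each contracted
ray $R$ satisfies
\[
D\cdot R<0,\qquad ((1-t)L+tD)\cdot R=0
\]
for the current value $t<1$. Thus $K\cdot R\le0$, with equality exactly when
$t=0$. Every small step is therefore a flop or a flip and preserves terminal
singularities. If $D$ is movable, then every step is small, and on the last
model $(1-t)L+tD$ is nef for all $t\le1$ close to $1$.
\end{Text}

From the classification of flips we need only the following.

\begin{Theorem}\label{thm:quote}
Let $V\to(Z\ni o)$ be a small contraction from a terminal threefold, whose fibre
over $o$ is an irreducible curve $C$ with $K_V\cdot C<0$.
\begin{enumerate}
\item \textup{(\cite[Theorem 2.2]{KM92})} A general element in $|-K_V|$ has at
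worst Du Val singularities. Thus $(V,|-K_V|)$ is canonical.
\item \textup{(\cite[Section 3, Theorem 3.3 and its proof]{CH11})} There is a
divisorial contraction $g\colon U\to V$ from a terminal threefold, of
discrepancy $1/r$ over a point on $C$ of index $r>1$, such that $-K_U$ is nef
over $Z$.
\end{enumerate}
\end{Theorem}

The morphism $g$ is constructed analytically. It is algebraic because it is
the blowup of an ideal of finite colength.

\section{Numerical results}\label{sec:num}
\begin{Text}
Let $V$ be a projective terminal threefold and $D$ a $\bQ$-Cartier Weil divisor.
We write $\chi(D)=\chi(\cO_V(D))$ and set
\[
\tau(V,D)=\chi(D)-\chi(D+K_V)=\chi(D)+\chi(-D),
\]
where the second equality is Serre duality. At each point $D$ is locally
equivalent to a multiple of $K_V$ \cite[5.2]{Km88}. For a fictitious
singularity $Q$ of type $\frac1{r_Q}(1,-1,b_Q)$ at which $D\sim iK_V$, put
$v_Q(D)=ib_Q\in\bZ/(r_Q)$. This is additive in $D$. Define a function
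$\beta_r$ on $\bZ/(r)$ by $\beta_r(v)=v(r-v)/2r$ for $0\le v\le r$.
Reid's formula \cite[10.2]{Re87} gives (compare \cite[Section 2]{Ka05})
\begin{equation}\label{eqn:RR}
\tau(V,D)=2\chi(\cO_V)+\tfrac12L\cdot D^2-\sum_Q\beta_{r_Q}(v_Q(D)).
\end{equation}
\end{Text}

\begin{Text}
On quasi-projective threefolds we use only differences of values of $\tau$,
between pairs $(V,D)$ which agree outside complete subsets. They are computed on
compatible projective completions, smooth along the boundary, and do not depend
on these. In particular let $V\to Z\leftarrow V'$ be small contractions, and let
$\ell(V,D)$ be the length of the first higher direct image of $\cO_V(D)$ on $Z$.
The Leray spectral sequence gives
\begin{equation}\label{eqn:local}
\tau(V,D)-\tau(V',D)=\ell(V',D)-\ell(V',D+K)-\ell(V,D)+\ell(V,D+K).
\end{equation}
This is a sum of integers attached to points of $Z$, and each can be computed
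on an \'etale neighbourhood.
\end{Text}

\begin{Lemma}\label{lem:step}
Let $F$ be a complete $\bQ$-Cartier prime divisor with $\tau(F)-\tau(0)\ge-1$.
If $L\cdot F\cdot D>0$, then $\tau(D+F)\ge\tau(D)$.
\end{Lemma}

\begin{proof}
For $0\le u,v<r$, the number $\beta_r(u)+\beta_r(v)-\beta_r(u+v)$ is $uv/r$ if
$u+v\le r$, and $(r-u)(r-v)/r$ otherwise. It is nonnegative, so by
(\ref{eqn:RR})
\[
\tau(D+F)-\tau(D)-\tau(F)+\tau(0)\ge L\cdot F\cdot D>0.
\]
The left side is an integer, hence at least $1$.
\end{proof}

\begin{Lemma}\label{lem:root}
Let $h\colon V\to X$ be a contraction from a terminal threefold with $\dim X>0$
and $R^ih_*\cO_V=0$ for $i>0$. Let $F$ be a $\bQ$-Cartier prime divisor
contracted to a point. Then $\tau(F)-\tau(0)\ge-1$ in each of the following
cases.
\begin{enumerate}
\item $L+F$ is $h$-nef and $h$-big.
\item $F$ is the only exceptional divisor of a birational contraction
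$g\colon V\to V'$ to a terminal threefold, and $-F$ is $g$-ample.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\tau(F)-\tau(0)=\chi(\cO_V(F)/\cO_V)-\chi(\cO_F)$. The fibres of $h$
have dimension at most two, so $H^2(\cO_F)$ is a quotient of $R^2h_*\cO_V=0$.
Hence $\chi(\cO_F)\le1$, and it remains to show $\chi(\cO_V(F)/\cO_V)\ge0$.

In the first case this sheaf has no higher cohomology, by vanishing.
In the second case $K_V-F\ge\rd{g^*K_{V'}}$. Thus $\cO_V(K_V-F)$ and
$\cO_V(K_V)$ have the same direct image on $V'$, and neither has higher direct
images. Serre duality gives $\chi(F)=\chi(\cO_V)$.
\end{proof}

\begin{Lemma}\label{lem:contr}
Let $g\colon U\to V$ be a birational contraction of terminal threefolds with
complete exceptional locus and with $-K_U$ $g$-nef. Let $D$ be a $\bQ$-Cartier
Weil divisor on $V$.
\begin{enumerate}
\item If $\rd{g^*D}$ is $\bQ$-Cartier and $g$-nef, then
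$\tau(U,\rd{g^*D})=\tau(V,D)$.
\item Assume that the only exceptional divisor $F$ contracts to a point and
that $-F$ is $g$-ample. Then $\tau(U,D_U)\le\tau(V,D)$ for every Weil divisor
$D_U$ with $g_*D_U=D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The sheaves of $\rd{g^*D}$ and of $K_U+\rd{g^*D}\ge\rd{g^*(K_V+D)}$ have
direct images $\cO_V(D)$ and $\cO_V(K_V+D)$, and no higher direct images.

(2) Write $D_U=g^*D+sF$. Since $\tau$ is even we may assume $s\le0$.
If $s\le-1$, then $L\cdot F\cdot D_U=-a(F,V)sF^3>0$, so
$\tau(D_U)\le\tau(D_U+F)$ by (\ref{lem:step}) and (\ref{lem:root}).
Repeating this we reach $\rd{g^*D}$, to which (1) applies.
\end{proof}

\section{Local analysis at a flop or a flip}\label{sec:flip}
\begin{Lemma}\label{lem:flop}
Let $V\dashrightarrow V'$ be the flop of an extremal ray on a $\bQ$-factorial
terminal threefold. Then $\tau(V,D)=\tau(V',D)$ for every Weil divisor $D$.
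\end{Lemma}

\begin{proof}
We use the description of flops in \cite{Ko89}. The base $Z$ is terminal, and
by (\ref{eqn:local}) we may assume that only one point $o\in Z$ is modified.
If $D$ is numerically trivial over $Z$, then it is $\bQ$-Cartier on $Z$ and
(\ref{lem:contr}(1)) applies. So we assume that $D$ is relatively ample on $V$,
and $-D$ on $V'$.

Let $\beta(V,D)$ be the part of the sum in (\ref{eqn:RR}) coming from points
over $o$. As $L$ is a pull-back from $Z$, the number $L\cdot D^2$ is the same on
both sides. Hence
\[
\tau(V,D)-\tau(V',D)=\beta(V',D)-\beta(V,D).
\]
This is an integer, so it suffices to show that its absolute value is less
than $1$. In the same way, (\ref{lem:contr}(1)) gives
\begin{equation}\label{eqn:basket}
\beta(V,jK)=\beta(Z,jK)=\beta(V',jK)\qquad(j\in\bZ).
\end{equation}
Let $r$ be the index of $o$. The indices of the points over $o$ divide $r$, so
we may assume $r>1$. We pass to the analytic germ and go through Mori's list
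\cite{Mo85}, \cite[Section 6]{Re87}, writing $Z^\sharp$ for the index one cover.

\emph{Type c$D/3$.} The basket of $o$ consists of two points of index $3$.
By (\ref{eqn:basket}) with $j=1$, so do the baskets of $V$ and $V'$ over $o$.
Both $\beta(V,D)$ and $\beta(V',D)$ therefore lie in $[0,2/3]$.

\emph{Types c$Ax/2$, c$D/2$, c$E/2$ and c$Ax/4$.} Here $Z^\sharp$ is given by
$x_1^2+\psi(x_2,x_3,x_4)=0$ in semi-invariant coordinates, and $x_4$ has even
weight. The involution $\iota\colon x_1\mapsto-x_1$ descends to $Z$. Move $D$
in its class on the germ so that it is effective and its preimage $D^\sharp$
contains no curve lying over the $x_4$-axis. Then $D^\sharp+\iota D^\sharp$ is
defined by a semi-invariant $h(x_2,x_3,x_4)$ with $h(0,0,x_4)\ne0$. Thus $h$ has
even weight, and $D+\iota D\sim jK_Z$ with $j$ even. Since $V$ and $V'$ are the
Proj of $\bigoplus_{m\ge0}\cO_Z(mD)$ and $\bigoplus_{m\ge0}\cO_Z(-mD)$, the
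involution identifies $(V',D)$ with $(V,jK-D)$. Hence
$\beta(V',D)=\beta(V,D-jK)$, which differs from $\beta(V,D)$ only in terms of
index $4$. There are none if $r=2$. If $r=4$, the basket of $o$ has exactly one
point of index $4$, and so has that of $V$ by (\ref{eqn:basket}) with $j=2$.
The difference is then at most $1/2$.

\emph{Type c$A/r$.} Here $Z^\sharp$ is given by $x_1x_2=g(x_3^r,x_4)$ with
weights $(1,-1,b,0)$ and $g(0,x_4)\neq0$. Let $g_j$ be the irreducible factors
of $g$ in $\bC\{x_3,x_4\}$. The divisors $D_j=(x_1=g_j=0)$ generate the class
group of $Z^\sharp$, with the single relation
$\sum D_j=\operatorname{div}x_1$ \cite[2.2.7]{Ko91}. Write
$D^\sharp\sim\sum d_jD_j$. As the class is invariant, a generator of $\mu_r$
changes all the $d_j$ by one constant. That constant is zero because
$\sum d_j$ is preserved. So $D^\sharp-\sum d_jD_j$ is the divisor of a
semi-invariant. After absorbing a power of $x_1$ and moving $D$ in its class,
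we may assume $D^\sharp=\sum d_jD_j$.

List the distinct values of the $d_j$ as $e_1,\dots,e_m$, in increasing or in
decreasing order. Let $G_i$ be the product of the $g_j$ with $d_j=e_i$. We may
take $G_i$ invariant, since its divisor is invariant and $G_i(0,x_4)\ne0$.
The charts
\[
u_iw_i=G_i,\qquad u_i=x_1/G_1\cdots G_{i-1},\qquad
w_i=x_2/G_{i+1}\cdots G_m
\]
glue to a small modification of $Z^\sharp$. On the $i$-th chart $D^\sharp$ has
equation $u_i^{e_i}\prod_{l<i}G_l^{e_l}$, so its degrees on the exceptional
curves are the differences $e_{i+1}-e_i$, up to a common sign. The two orders
therefore give the covers of $V$ and $V'$. Only the origins of the charts have
nontrivial stabilisers. The $i$-th origin contributes $k_i=\ord G_i(0,x_4)$
fictitious singularities of type $\frac1r(1,-1,b)$, with $v_Q(D)=\pm e_i$.
In either order the sum is $\sum k_i\beta_r(e_i)$.
\end{proof}

\begin{Theorem}\label{thm:flip}
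Let $V\to Z$ be a small contraction from a terminal threefold with $-K_V$
relatively ample, and let $V^+$ be its flip. Let $D$ be a $\bQ$-Cartier Weil
divisor numerically proportional to $K_V$ over $Z$.
Then $\tau(V,D)\ge\tau(V^+,D)$.
\end{Theorem}

\begin{proof}
By (\ref{eqn:local}) we may work on an \'etale neighbourhood of one point
$o\in Z$, outside which $Z$ is smooth. On a suitable neighbourhood the
components of the fibre are numerically independent. We can then flip one
$K$-negative curve at a time, refining the neighbourhood at each step, until
$K$ is nef (compare \cite[Section 8]{Km88}). The divisor $D$ stays
$\bQ$-Cartier, being $\bQ$-linearly equivalent to a multiple of $K$. The last
model has a small crepant morphism to $V^+$, which preserves $\tau$ by
(\ref{lem:contr}(1)). It is thus enough to treat an irreducible fibre $C$.

Put $\cL=|-K_V|$. The pair $(V,\cL)$ is canonical by (\ref{thm:quote}(1)).
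Let $\nu(V,C)$ be the number of divisors $G$ with centre in $C$ and
$\ord_G\cL=a(G,V)$. It is finite, because they all appear on any log resolution
of $\cL$. We use induction on $\nu(V,C)$.

Take $g\colon U\to V$ as in (\ref{thm:quote}(2)), with exceptional divisor $F$.
The number $\ord_F\cL$ is congruent to $1/r$ modulo $\bZ$ and lies in $[0,1/r]$.
So $F$ is counted in $\nu(V,C)$. Let $U_1\to U$ be a small
$\bQ$-factorialisation, and put $a^+=a(F,V^+)>0$. The divisor $K_{U_1}-a^+F$ is
the push-forward, from a common resolution, of the pull-back of $K_{V^+}$.
It is movable over $Z$ and its ample model is $V^+$. Applying (\ref{txt:mmp}) to
it, we obtain flops and flips $U_1\dashrightarrow U_2$ and a morphism
$g^+\colon U_2\to V^+$. By the last sentence of (\ref{txt:mmp}), the divisor
$-K_{U_2}\equiv-a^+F$ is nef over $V^+$.

Decompose each flip in $U_1\dashrightarrow U_2$ as in the first paragraph, and
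let $C'\subset V'$ be one of the irreducible flipping curves that occur. As $F$
is crepant for $(V,\cL)$, the transform $\cL'$ of $\cL$ is a subsystem of the
anticanonical system of the germ $C'\subset V'$, and $(V',\cL')$ is crepant to
$(V,\cL)$. A divisor $G$ counted in $\nu(V',C')$ satisfies
\[
a(G,V')=\ord_G|-K_{V'}|\le\ord_G\cL'\le a(G,V').
\]
It is therefore counted in $\nu(V,C)$. It is exceptional over $V'$, so it is not
$F$. Hence $\nu(V',C')<\nu(V,C)$. By induction and (\ref{lem:flop}), $\tau$ does
not increase along $U_1\dashrightarrow U_2$, for any Weil divisor.

Take the divisor $D'=\rd{g^{+*}D}$ on $U_2$. It is $g^+$-nef because $-F$ is.
By (\ref{lem:contr}),
\[
\tau(V,D)\ge\tau(U,D')=\tau(U_1,D')\ge\tau(U_2,D')=\tau(V^+,D).\qedhere
\]
\end{proof}

\section{Du Val sections on threefolds}\label{sec:three}
In this section $f\colon Y\to X$ is as in (\ref{thm:three}).

\begin{Lemma}\label{lem:generic}
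Outside finitely many fibres, $Y$ is smooth and the base scheme of $|L|$ is
empty or a smooth curve.
\end{Lemma}

\begin{proof}
If $\dim X=1$, a general fibre is a smooth del Pezzo surface. Its anticanonical
base scheme is empty or, in degree one, the transversal intersection of two
members. The claim follows by base change. If $\dim X\ge2$, remove the finitely
many fibres which have dimension two or contain a singular point. For a
morphism with fibres of dimension at most one and $R^1f_*\cO_Y=0$, every
relatively nef line bundle is relatively generated \cite[12.1]{Li69}.
\end{proof}

\begin{Proposition}\label{prp:fixed}
The system $|L|$ has no fixed component.
\end{Proposition}

\begin{proof}
Let $V\to Y$ be a small $\bQ$-factorialisation. We denote by $h$ the morphism
to $X$ from $V$ or any of its models. Write $L=M+B$, where $B$ is the fixed part
of $|L|$, and suppose $B\ne0$. By (\ref{lem:generic}), $h(B)$ is finite.

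\emph{Step 1. Every component $F$ of $B$ has $\tau(F)-\tau(0)\ge-1$.}
Apply (\ref{txt:mmp}) to $L+F$. Each contracted ray is $F$-negative, so its
locus lies in $F$. After flops and flips we reach a model on which either $L+F$
is nef, or the next step contracts $F$. In the first case $L+F$ is also $h$-big,
since $F$ is vertical. In the second case the contraction is $K$-negative,
because the steps with $t=0$ are over $Y$ and hence small. Its target is then
terminal. So the inequality holds on that model by (\ref{lem:root}). It holds on
$V$ by (\ref{lem:flop}) and (\ref{thm:flip}), since $\tau(0)=2\chi(\cO)$ does
not change.

\emph{Step 2. We have $\tau(L)\ge\tau(M)$.}
Let $0<B'\le B$. Then $L^2\cdot B'>0$, since $L$ is ample on $Y$. On the
preimage of a general member of a very ample multiple of $L$, the curve cut out
by $B'$ is contracted by a nonconstant projective morphism. Its
self-intersection is nonpositive, so $L\cdot B'^2\le0$. Thus
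$L\cdot B'\cdot(L-B')>0$, and some component $F$ of $B'$ has
$L\cdot F\cdot(L-B')>0$. By (\ref{lem:step}), $\tau(L-B'+F)\ge\tau(L-B')$.
Start with $B'=B$ and repeat.

\emph{Step 3.} For $D=M$ and for $D=K+M=-B$, the sheaves $R^ih_*\cO(D)$ with
$i>0$ have finite length. Put
\[
e(V,D)=\sum_{i>0}(-1)^i\len R^ih_*\cO_V(D).
\]
The sheaves $\cO_V(L)$ and $\cO_V$ have no higher direct images, and
$h_*\cO_V(M)=h_*\cO_V(L)$. Hence
\begin{align*}
0\le\tau(L)-\tau(M)&=\chi(\cO_V(L)/\cO_V(M))-\chi(\cO_B)\\
&=-e(V,M)+e(V,K+M)-\len\bigl(\cO_X/h_*\cO_V(-B)\bigr).
\end{align*}
The last length is positive, so
\begin{equation}\label{eqn:gap}
e(V,K+M)-e(V,M)\ge1.
\end{equation}

Apply (\ref{txt:mmp}) to the movable divisor $M$. Let $V'$ be a model on which
$L+M$ is nef, corresponding to $t=1/2$, and let $V''$ be the last model. The
divisors $L+M$ and $M$ are $h$-big, since $B$ is vertical. By vanishing,
\[
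e(V',M)=0,\qquad e(V'',K+M)=0.
\]
At a step $V_i\dashrightarrow V_{i+1}$, the Leray spectral sequence gives
\[
e(V_{i+1},D)-e(V_i,D)=\ell(V_i,D)-\ell(V_{i+1},D).
\]
By (\ref{eqn:local}), (\ref{lem:flop}) and (\ref{thm:flip}), the left side of
(\ref{eqn:gap}) does not decrease. Therefore $e(V',K+M)\ge1$. On the other hand
$M$ is ample on $V_{i+1}$ over the base of the step, so
$\ell(V_{i+1},K+M)=0$ and $e(V_i,K+M)$ does not decrease either. This gives
$e(V',K+M)\le e(V'',K+M)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of \textup{(\ref{thm:three})}]
The system $\cL=|L|$ is mobile by (\ref{prp:fixed}). Suppose that its canonical
threshold $c$ is less than $1$. As $Y$ is terminal, $c>0$. The exceptional
divisors $G$ with $a(G,Y)=c\ord_G\cL$ form a nonempty finite set. Order it by
declaring $G\succeq F$ when
\[
\ord_GD/a(G,Y)\ge\ord_FD/a(F,Y)
\]
for every effective Cartier divisor $D$ on $Y$. Choose a maximal element $F$,
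and put $a=a(F,Y)$ and $m=\ord_F\cL=a/c$. By \cite[1.4.3]{BCHM} and passage to
an ample model, there is a birational contraction $g\colon U\to Y$ whose only
exceptional divisor is $F$, with $-F$ $g$-ample. The pair $(U,c\cL_U)$ is
canonical, where $\cL_U$ is the strict transform.

We claim that $U$ is terminal. Otherwise some $G$, exceptional over $U$, has
$a(G,U)=0$. Then $\ord_G\cL_U=0$, so $G$ belongs to our set. Moreover
$a(G,Y)=a\ord_GF$, while $\ord_GD\ge\ord_FD\cdot\ord_GF$ for every effective
$D$. Thus $G\succeq F$, contrary to maximality.

For small rational $\varepsilon>0$ the divisor $g^*L-\varepsilon F$ is ample
over $X$, and
\[
-K_U\sim_\bQ(1-c')(g^*L-\varepsilon F)+c'\cL_U,\qquad
c'=\frac{a-\varepsilon}{m-\varepsilon}<c.
\]
The pair $(U,c'\cL_U)$ is terminal. Taking general members with small
coefficients, we find an effective $\Delta\sim_\bQ-K_U$ such that $(U,\Delta)$
is terminal and klt. The ample model $Y_1$ of $-K_U$ over $X$ exists by
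\cite{BCHM}. As $-K_U$ is the sum of an ample and a movable divisor,
$U\dashrightarrow Y_1$ is small. The pair $(Y_1,\Delta)$ is crepant to
$(U,\Delta)$, so $Y_1$ is terminal. Thus $Y_1\to X$ satisfies the hypothesis of
(\ref{prp:fixed}). But every element in $|-K_{Y_1}|$ contains $F$ with
multiplicity at least $m-a>0$. This is a contradiction.
\end{proof}

\section{Canonical sections in higher dimension}\label{sec:high}
For $n=3$, (\ref{thm:high}) follows from (\ref{thm:three}). We now assume
$n\ge4$. The next three lemmas follow the method of \cite{Am99}, \cite{Km00}
and \cite{AT16}. We give proofs because $N$ need not be proportional to $A$ and
$Y$ need not be terminal.

\begin{Lemma}\label{lem:nonvan}
Let $(W,\Delta)$ be a projective klt pair of dimension $d$ and $A$ an ample
Cartier divisor. If $-(K_W+\Delta)-sA$ is ample for some
$s\ge\max\{d-3,-1\}$, then $H^0(W,A)\ne0$.
\end{Lemma}

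\begin{proof}
The divisor $A-(K_W+\Delta)$ is ample, so for $d\le2$ this is Kawamata's
non-vanishing theorem \cite[3.1]{Km00}. Let $d\ge3$ and $p(t)=\chi(tA)$.
By vanishing and duality,
\[
p(1)=h^0(A),\quad p(0)=1,\quad p(-1)=\dots=p(3-d)=0,\quad(-1)^dp(2-d)\ge0.
\]
The cubic $q(t)=\sum_i(-1)^i\binom{d-3}{i}p(t-i)$ therefore has $q(0)=1$,
$q(-1)\le0$ and $q(1)=h^0(A)-(d-3)$. Its coefficient of $t^2$ is
$-\frac14(K_W+(d-3)A)\cdot A^{d-1}>0$. Hence $q(1)\ge q(1)+q(-1)>2$.
\end{proof}

\begin{Lemma}\label{lem:lct}
The system $|A|$ is nonempty, and $(Y,(n-2)|A|)$ is klt.
\end{Lemma}

\begin{proof}
Since $X$ is affine, the first claim is (\ref{lem:nonvan}) on a general fibre.
Suppose that the log canonical threshold $c$ of $|A|$ is at most $n-2$. Let $D$
be the average of many general members, and let $W$ be a minimal log canonical
centre of $(Y,cD)$. It lies in the base locus of $|A|$. The coefficients of
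Cartier divisors through a point of a log canonical pair sum to at most the
dimension \cite[18.22]{Ko92}. Applied to a general slice transversal to $W$,
this gives $c\le n-\dim W$.

By subadjunction (\cite{Km98}, and \cite{FH23} for nonprojective varieties),
$W$ is normal and carries a klt pair with
\[
-(K_W+\Delta_W)\sim_\bQ-(K_Y+cD+\tfrac12N)|_W
\sim_\bQ(\tfrac12N+(n-3-c)A)|_W.
\]
Apply (\ref{lem:nonvan}) with $s=n-3-c$ to a component of a general fibre of
$W\to f(W)$. We obtain $H^0(W,A)\ne0$. As $A-(K_Y+cD)$ is $f$-ample, the
vanishing theorem for log canonical centres \cite[11.1]{Fu11} shows that
$H^0(Y,A)\to H^0(W,A)$ is surjective. This is impossible for $W$ in the base
locus.
\end{proof}

\begin{Text}
Take general $H_1,\dots,H_{n-3}\in|A|$. For $3\le k\le n$ put
$Y_k=H_1\cap\dots\cap H_{n-k}$, so that $Y_n=Y$. Let $\cA$ denote the
restriction of $|A|$ to $Y_k$.
\end{Text}

\begin{Lemma}\label{lem:ladder}
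Each $Y_k$ is klt, and terminal outside a subset of codimension at least four.
It meets $f^{-1}(P)$, and near $P$ the map $Y_k\to f(Y_k)$ is a contraction to
a variety of positive dimension.
\end{Lemma}

\begin{proof}
Take a log resolution $\mu\colon\tilde Y\to Y$ of $|A|$. For a prime divisor $G$
on it put $a_G=a(G,Y)$ and $m_G=\ord_G|A|$. Let $\tilde Y_k$ be the intersection
of the members of the free part corresponding to $H_1,\dots,H_{n-k}$.
If $m_G\ge1$, then (\ref{lem:lct}) gives
\[
a_G-(n-k)m_G>m_G-1\ge0.
\]
If $m_G=0$, then $a_G>-1$. By descending induction and adjunction, $\cA$ has no
fixed component on $Y_{k+1}$, the pair $(Y_{k+1},Y_k)$ is plt, $Y_k$ is klt, and
\[
K_{\tilde Y_k}=\mu^*K_{Y_k}+\sum_G(a_G-(n-k)m_G)\,G|_{\tilde Y_k}.
\]
An exceptional $G$ has nonpositive coefficient only if $m_G=0$ and
$\dim\mu(G)\le n-4$. The generic points of $G|_{\tilde Y_k}$ then map outside
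the base locus of $|A|$, so its image has dimension at most $k-4$. This proves
the first claim.

We have $-K_{Y_k}=N+(k-3)A$, omitting restrictions. For $k\ge4$ vanishing gives
$H^1(Y_k,-A)=0$. Hence $\cO_X\to f_*\cO_{Y_k}$ is surjective for every $k$.
No component of $Y_k$ lies in $f^{-1}(P)$, by the general choice of
$\tilde Y_k$.

It remains to see that $Y_k$ meets $f^{-1}(P)$. Suppose that $k\ge4$ and that
the fibre of $Y_k$ over $P$ has positive dimension, as it does for $k=n$.
Then the ample divisor $Y_{k-1}$ meets it. If $k\ge5$, the intersection is not a
single point. For otherwise $\cO_{Y_{k-1}}(-A)$ has a section which is nonzero
at that point, and it lifts to $Y_k$ since $H^1(Y_k,-2A)=0$. But every section
of $\cO_{Y_k}(-A)$ vanishes on a connected fibre of positive dimension.
We conclude by induction.
\end{proof}

\begin{Text}
Let $\cN_k$ be the system of $N=-(K_{Y_k}+(k-3)A)$ on $Y_k$. For $k\ge4$ the
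sheaf $\cO_{Y_k}(N)$ is Cohen--Macaulay, so there is an exact sequence
\[
0\to\cO_{Y_k}(N-A)\to\cO_{Y_k}(N)\to\cO_{Y_{k-1}}(N)\to0.
\]
Since $N-A-K_{Y_k}=2N+(k-4)A$ is $f$-ample, every section on $Y_{k-1}$ lifts.
Thus $\cN_k$ restricts to $\cN_{k-1}$. The threefold $Y_3$ is terminal and
$\cN_3=|-K_{Y_3}|$, so $(Y_3,\cN_3)$ is klt by (\ref{thm:three}).
\end{Text}

The first step upward needs a separate argument, because
$K_{Y_4}+Y_3+\cN_4$ is trivial rather than negative.

\begin{Proposition}\label{prp:four}
The pair $(Y_4,\cN_4)$ is klt around the fibre over $P$.
\end{Proposition}

\begin{proof}
Take a log resolution $\mu\colon\tilde Y\to Y_4$ of $\cN_4$, and put
$a_G=a(G,Y_4)$ and $m_G=\ord_G\cN_4$ for prime divisors $G$ on it. After
shrinking $X$, the centre of every $G$ with $a_G\ne0$ or $m_G\ne0$ meets the
fibre.

Let $\Theta$ be the pull-back of a principal divisor on $X$ which passes through
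$P$ and does not contain $f(Y_3)$. Fix $\varepsilon>0$ such that
$(Y_3,\cN_3+\varepsilon\Theta)$ is klt. For $0<\delta<1$ the pair
$(Y_4,Y_3+(1-\delta)\cN_4+\varepsilon\Theta)$ is plt near $Y_3$, and its log
canonical divisor is numerically $-\delta N$. By connectedness it is plt around
the whole fibre. Letting $\delta$ tend to $0$, we obtain
\begin{equation}\label{eqn:lc}
m_G+\varepsilon\ord_G\Theta\le a_G+1
\end{equation}
for the divisors $G$ above.

Suppose that $m_E=a_E+1$ for some $E$, and let $W=\mu(E)$. By inversion of
adjunction $W$ is disjoint from the ample divisor $Y_3$, so it is finite over
$X$. By (\ref{eqn:lc}) it does not lie in the fibre over $P$, although it meets
that fibre. Hence $\dim f(W)=\dim W\ge1$, and $Y_4$ is terminal at the generic
point of $W$ by (\ref{lem:ladder}).

There is a local section $\sigma$ of $\cO_{Y_4}(N)$ at that point with
$\ord_E\sigma<a_E+1$. This is clear if $Y_4$ is smooth there. Otherwise $W$ is a
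curve. A general hyperplane section through a general point of $W$ is then a
germ of a terminal threefold, on which $N$ is anticanonical. This germ has a
Du Val elephant \cite[6.4]{Re87}. So the system of all local sections is klt on
it, and hence on $Y_4$ by inversion of adjunction.

Choose a rational $\lambda<2$ with $\ord_E\sigma+a_E+1<\lambda m_E$, and set
\[
\cJ=\mu_*\cO_{\tilde Y}\Bigl(K_{\tilde Y}+
\Bigl\lceil\mu^*(N-K_{Y_4})-\lambda\sum m_GG\Bigr\rceil\Bigr)
\subseteq\cO_{Y_4}(N).
\]
A local section $s$ belongs to $\cJ$ exactly when
$\ord_Gs+a_G+1>\lambda m_G$ for all $G$ over its domain. Thus
$\sigma\notin\cJ$, whereas every global section belongs to $\cJ$ by
(\ref{eqn:lc}). The divisor inside the round up is the sum of $\lambda$ times
the free part of $\mu^*\cN_4$ and of $\mu^*((2-\lambda)N+A)$. It is nef and big
over $X$, so $R^1f_*\cJ=0$. Consequently
\[
f_*(\cO_{Y_4}(N)/\cJ)=0.
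\]

The support of this quotient contains $W$ and lies in the non-klt locus of
$(Y_4,\lambda\cN_4)$. By (\ref{lem:generic}), the pair $(Y_3,\lambda\cN_3)$ is
klt over the complement $X^\circ$ of a finite subset of $X$. Over $X^\circ$ the
support is therefore disjoint from $Y_3$, and so it is finite over $X^\circ$.
It is nonempty there because $\dim f(W)\ge1$. The direct image is then nonzero,
a contradiction.
\end{proof}

\begin{proof}[Proof of \textup{(\ref{thm:high})}]
We first show by induction that $(Y_k,\cN_k)$ is klt around the fibre. This is
known for $k\le4$. For $k\ge5$ the pair $(Y_k,Y_{k-1}+\cN_k)$ is plt near
$Y_{k-1}$, and its log canonical divisor is $-(k-4)A$. Since $Y_{k-1}$ meets the
fibre, connectedness shows that the pair is plt around the whole fibre.

We next show by induction that $(Y_k,\cN_k+(k-3)\cA)$ is klt around the fibre.
By inversion of adjunction, $(Y_k,Y_{k-1}+\cN_k+(k-4)\cA)$ is plt near
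$Y_{k-1}$. As $Y_{k-1}$ is a member of $\cA$ and not a fixed component, the
claim holds near $Y_{k-1}$. Away from $Y_{k-1}$ the system $\cA$ is free, and
the claim follows from the first paragraph. The case $k=n$ is the theorem.
\end{proof}

\section{Examples at the boundary of the range}\label{sec:ex}
\begin{Text}\label{txt:quot}
We use fourfold quotient singularities of the kind studied in \cite{MMM88}.
Let $r=4k+1$, where $k$ is a positive multiple of $15$, and let $Q_r$ be the
quotient of $\bC^4$ of type $\frac1r(-1,3,8,10)$. The action is free outside the
origin. The age of its $j$-th element is $1+\varphi(j/r)$, where
\[
\varphi(x)=20x-\rd{3x}-\rd{8x}-\rd{10x}.
\]
We have $\varphi(0)=0$, and $\varphi$ increases strictly between its jumps.
Its values at the jumps in $(0,1)$ are as follows.
\begin{center}
\begin{tabular}{l|l}
\hline
\multicolumn{1}{c|}{$x$}&\multicolumn{1}{c}{$\varphi(x)$}\\
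\hline
$1/3,\ 2/3$&$2/3,\ 1/3$\\
$1/8,\dots,7/8$&$1/2,\ 1,\ 1/2,\ 0,\ 1/2,\ 0,\ 1/2$\\
$1/10,\dots,9/10$&$1,\ 1,\ 1,\ 0,\ 0,\ 1,\ 0,\ 0,\ 0$\\
\hline
\end{tabular}
\end{center}
No $j/r$ with $0<j<r$ is a jump. All the ages thus exceed $1$, and $Q_r$ is
terminal by the Reid--Tai criterion \cite[4.11]{Re87}.

The element $j=r-k$ gives the divisor $G$ with weights
$\frac1r(k,k+1,2,2k+3)$, whose discrepancy is $5/r$. The order along $G$ of an
anticanonical divisor is congruent to $5/r$ modulo $\bZ$. It is not $5/r$,
because $5$ is not in the semigroup generated by $k$, $k+1$, $2$ and $2k+3$.
So it is at least $a(G,Q_r)+1$.
\end{Text}

\begin{proof}[Proof of \textup{(\ref{thm:sharp})}]
Let $\bC^\times$ act on $\bC^{n+1}$ with weights
\[
(\underbrace{r,\dots,r}_{n-3},1,-3,-8,-10).
\]
Let $X$ be the affine quotient and $P$ the image of the origin. Let $Y$ be the
quotient of the open set where some coordinate of positive weight is nonzero.
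Then $f\colon Y\to X$ is a small contraction with fibre $\bP(r,\dots,r,1)$ over
$P$. The charts of $Y$ are $\bC^n$ and copies of $Q_r\times\bC^{n-4}$, so $Y$ is
terminal. The divisor $A=\cO(r)$ is Cartier and $f$-ample, and
\[
-K_Y\equiv(n-3-20/r)A.
\]
Choose $r>20/\varepsilon$. By (\ref{txt:quot}), $(Y,S)$ is not plt for any
$S\in|-K_Y|$. By inversion of adjunction, no such $S$ is normal with canonical
singularities.
\end{proof}

The other hypotheses of (\ref{thm:main}) are needed as well.

\begin{Example}
For $n\ge5$, the projection $Q_r\times\bP^{n-4}\to Q_r$ with $A=\cO(1)$ has
$K_Y+(n-3)A\equiv0$ and no canonical elephant. So the ampleness of $N$ cannot be
weakened to nefness. The identity map of $Q_r$ shows that the fibre must have
positive dimension.
\end{Example}

\begin{Example}
Let $n\ge4$ and $Y=\bP(1,1,1,1,5,\dots,5)$ with $A=\cO(5)$. Then $Y$ is klt and
smooth in codimension three, and $N=\cO(4)$ is ample. But $Y$ is not canonical.
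So $X$ cannot be a point.
\end{Example}

\begin{Example}
The weighted blowup of $\bC^3$ with weights $(3,8,10)$ is canonical, since the
ages in its three charts are the numbers $1+\varphi(x)$ from the table in
(\ref{txt:quot}). Its elephants come from functions of weighted order at least
$20$. Each such function has order at least $6$ for the weights $(1,2,3)$, so no
elephant gives a plt pair. Thus in codimension three terminal cannot be
replaced by canonical.
\end{Example}

\begin{Remark}
The contractions in (\ref{thm:sharp}) are small. We do not know whether the
range of (\ref{thm:main}) can be enlarged for divisorial contractions alone.
\end{Remark}

\end{document}
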